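# A sextic lower bound for the Hilbert number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$ we construct a real planar polynomial vector field of degree at most $35k$ with at least $2k^6$ nested hyperbolic limit cycles. The best previous lower bound for the Hilbert number had order $n^4$. In particular, the exponent in Smale's thirteenth problem, if one exists, is at least $6$.

## 1. Introduction

Let $\mathcal H(n)$ be the supremum of the number of limit cycles of real planar polynomial vector fields of degree at most $n$. The second part of Hilbert's sixteenth problem asks for $\mathcal H(n)$. Smale's thirteenth problem [S] asks whether $\mathcal H(n)\le n^q$ for a universal constant $q$. A recent preprint [O] asserts that $\mathcal H(n)$ is finite, without an effective bound.

**Previous lower bounds.**

- Christopher and Lloyd [CL] improved Otrokov's quadratic bound to order $n^2\log n$. See also [HL] and, for a construction by canard cycles, [ACDP].
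- Qin and Sun [QS] gained a further logarithmic factor.
- Liu, Qin and Sun [LQS] obtained order $n^{2.221004}$.
- Lundberg [L] obtained the best bound so far: $m^4$ nested hyperbolic limit cycles in degree at most $12m$, so that $\liminf \mathcal H(n)/n^4\ge12^{-4}$.

We show that the growth of $\mathcal H$ is faster than quartic.

**Theorem 1.** *For every integer $k\ge1$ there is a real planar polynomial vector field of degree at most $35k$ with at least $2k^6$ nested hyperbolic limit cycles. Hence*
$$\liminf_{n\to\infty}\frac{\mathcal H(n)}{n^6}\ \ge\ \frac{2}{35^{6}}.$$

Thus $\mathcal H(n)=O(n^q)$ is false for every $q<6$. We do not decide whether some polynomial upper bound holds.

Theorem 1 follows from a result on fields of bounded degree in one variable.

**Theorem 2.** *For every integer $N\ge1$ there is a real polynomial vector field whose components have degree at most $24N$ in $x$ and at most $9$ in $y$, and which has at least $2N^3$ nested hyperbolic limit cycles.*

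These fields have $O(N)$ monomials. So the maximal number of limit cycles also grows at least cubically in the number of monomials; compare the quadratic bound in [GS].

**Method and credit.** Our starting point is the approach of Huzak and Kristiansen [HK] to regularized piecewise linear systems. There, orbits slide inside a thin layer around a line, first contracting and then expanding. Limit cycles are read off from a scalar divergence integral. That integral and the half-map of [CF] are governed by rational differentials whose degrees do not depend on the exponents of the transition maps.

In [HK] this low degree gives an upper bound. We use it in the opposite direction: a layer of degree $O(N)$ with balanced contraction and expansion can produce a weight $x^m$ with $m$ arbitrarily large. Our layers differ from those of [HK], and we prove everything we need about them.

We place such a layer across the ovals of a Hamiltonian $y^2+\phi(x)$. The first-order displacement is then a sum of $x^{m+1}\phi'(x)$ over the *real* roots of $\phi(x)=h$. The sum over *all* roots is a polynomial in $h$. If $\phi$ has a pole of order about $N$ at infinity, this polynomial has degree only about $N$ even when $m$ is about $N^2$. A second layer cancels it. What remains is the contribution of the nonreal roots, which we make oscillate about $N^2$ times on each of $N$ intervals.

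The degree saving in this trace was suggested by the roots-of-unity identities in Waring's problem for polynomials [NS]. We also use rotated vector fields [D] and a form of Kronecker substitution, and claim no novelty for these two devices.

**Notation.** Fix $N\ge 1$ and put
$$d=2N+2,\qquad m=d(d-2)=4N(N+1),\qquad r=\frac m2-1\ge 2N^2 .$$
Both $d$ and $m$ are even, and $4\le d\le4N$. Several real parameters will be chosen successively. No degree bound depends on their values.

## 2. A sum over real roots with many sign changes

Put $\beta_l=m^{\,l-N-1}$ for $1\le l\le N+1$. For $1\le l\le N$ and $0\le s\le r$, define
$$\theta_s=\frac{(2s+1)\pi}{2m},\qquad h_{l,s}=\frac{\beta_l}{\cos\theta_s},\qquad K_l=[h_{l,0},h_{l,r}].$$
The points $h_{l,s}$ increase with $s$. Since $\cos\theta_r=\sin(\pi/2m)>1/m$, we have $K_l\subset(\beta_l,\beta_{l+1})$. Let $K=\bigcup_l K_l\subset(0,1)$.

**Proposition 3.** *There exist a real rational function $\phi$, a real polynomial $p$ of degree at most $d-1$, and disjoint compact intervals $I_1,\dots,I_{4N}$ with the following properties.*

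*(a) The denominator $D$ of $\phi$ has degree $2N$ and is positive on $\mathbb R$. At infinity, $\phi(x)\sim Cx^d$ with $C>0$.*

*(b) On each $I_j$ we have $x\phi'(x)\neq0$. For $h\in K$, every real root of $\phi(x)=h$ lies in some $I_j$. For $j\le d$ we have $\phi(I_j)\supset K$.*

*(c) The function*
$$E(h)=p(h)-\sum_{x\in\mathbb R:\ \phi(x)=h}x^{m+1}\phi'(x) \tag{1}$$
*satisfies $(-1)^sE(h_{l,s})>0$ for all $l,s$.*

*Proof.* Let $T_d$ be the Chebyshev polynomial of degree $d$, and let $u_0$ be one of its zeros. For a large $\rho>1$, set
$$f_l(u)=\frac{2\beta_l u}{1+u^2}\quad(l\le N),\qquad f_{N+1}(u)=T_d(u+u_0),\qquad \phi(x)=\sum_{l=1}^{N+1}f_l(x/\rho^l).$$
Then $\phi$ has $2N$ simple poles $\pm i\rho^l$ and a pole of order $d$ at infinity. This gives (a). For every $h\in\mathbb C$, the equation $\phi(x)=h$ has $2N+d$ complex roots, counted with multiplicity.

*The trace.* Define
$$p(h)=\sum_{x\in\mathbb C:\ \phi(x)=h}x^{m+1}\phi'(x).$$
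This function is continuous on $\mathbb C$ and holomorphic off a finite set, so it is entire. It is real on $\mathbb R$.

For large $|h|$, each root is near a pole of $\phi$. Near a finite pole, $x^{m+1}\phi'(x)=O(|\phi(x)|^2)$. Near infinity, since $m+d=d(d-1)$,
$$x^{m+1}\phi'(x)=O(|x|^{m+d})=O(|\phi(x)|^{d-1}).$$
Hence $p$ is a polynomial of degree at most $d-1$. With this $p$, the function $E(h)$ is the sum of $x^{m+1}\phi'(x)$ over the nonreal roots.

*Location of the roots.* Every $f_l$ vanishes at $0$, and $f_1,\dots,f_N$ also vanish at infinity. Therefore, as $\rho\to\infty$,
$$\phi(\rho^l u)\longrightarrow f_l(u)\quad\text{locally uniformly on }\mathbb C\setminus\{0,\pm i\}. \tag{2}$$
For $0<h<1$, the roots of $f_l(u)=h$ are as follows.

- If $l\le N$ and $h<\beta_l$, there are two simple real roots, with $0<u^-<1<u^+$.
- If $l\le N$ and $h>\beta_l$, there are two simple roots $e^{\pm i\theta}$, with $0<\theta<\pi/2$ and $\cos\theta=\beta_l/h$.
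- If $l=N+1$, there are $d$ simple nonzero real roots, separated by the critical points of $f_{N+1}$.

By (2) and Rouché's theorem, each such root $u$ gives a unique root $\rho^l(u+o(1))$ of $\phi=h$. This holds uniformly for $h$ in compact subsets of $(0,1)\setminus\{\beta_l\}$. The resulting root is simple and analytic in $h$. By conjugation symmetry, it is real exactly when $u$ is real. For $h\in K$ and large $\rho$, we obtain $2N+d$ distinct roots in this way, so there are no others.

Let $I_1,\dots,I_d$ be the intervals traced by the $d$ roots of scale $\rho^{N+1}$ as $h$ ranges over $[h_{1,0},h_{N,r}]$. For each $2\le l\le N$, take also the two intervals traced by the roots of scale $\rho^l$ as $h$ ranges over $[h_{1,0},h_{l-1,r}]$. The roots of scale $\rho$ are never real for $h\in K$. This gives $d+2(N-1)=4N$ intervals. For large $\rho$ they are disjoint and satisfy (b).

*The signs.* Let $h\in K_l$. The nonreal roots are the pairs of scales $\rho,\dots,\rho^l$. At $x=\rho^j u$ we have
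$$x^{m+1}\phi'(x)=\rho^{jm}\,u^{m+1}\frac{d}{du}\phi(\rho^ju),$$
so the pair of scale $\rho^l$ gives the leading term of $E(h)$.

Write $h=\beta_l/\cos\theta$ and $u=e^{i\theta}$. Differentiating $f_l(e^{i\theta})=\beta_l/\cos\theta$ gives $uf_l'(u)=-ih\tan\theta$. Consequently
$$\lim_{\rho\to\infty}\rho^{-lm}E(h)=2\operatorname{Re}\big(u^{m+1}f_l'(u)\big)=2h\tan\theta\,\sin m\theta .$$
Since $\sin m\theta_s=(-1)^s$, property (c) holds for large $\rho$. ∎

From now on $\phi$, $p$ and the $I_j$ are fixed. Choose pairwise disjoint open intervals $J_j\supset I_j$ on which $x\phi'(x)\ne0$. Put $I=\bigcup I_j$ and $J=\bigcup J_j$.

## 3. Layers with arbitrary exponents

Let $A$ be a real rational function without real poles, $B$ a real polynomial, and $L>0$. Consider the *layer equation*
$$\phi'(x)\frac{dx}{dz}=G_\varepsilon(x,z),\qquad G_\varepsilon(x,z)=-\frac{2Lz}{(1+z^2)^2}A(x)+\frac{\varepsilon B(x)}{1+z^2}, \tag{3}$$
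for $x\in J$ and $z\in\mathbb R$. Put $v=A/\phi'$ and $b=B/\phi'$. The substitution $z=\tan\vartheta$ turns (3) into
$$\frac{dx}{d\vartheta}=\Theta'(\vartheta)\,v(x)+\varepsilon b(x),\qquad \Theta(\vartheta)=L\cos^2\vartheta,\qquad |\vartheta|\le\frac\pi2. \tag{4}$$
So initial and final values at $z=\pm\infty$ make sense.

The point of the next lemma is that its degree bounds do not depend on the exponents $\lambda_j$.

**Lemma 4.** *Let $A_0$ be either $x\phi'(x)$ or $1$. Put $v_0=A_0/\phi'$, and let $\tau$ be a primitive of $1/v_0$ on $J$. Let $\alpha>0$, and let $\lambda_j>0$ and $c_j\in\mathbb R$ for $1\le j\le4N$. Then one can choose*

- *$A=A_0\chi$, where $\chi$ is a quotient of two polynomials of degree $8N$ with positive denominator,*
- *a polynomial $B$ of degree less than $4N$, and a number $L>0$,*

*so that the following holds. Let $\sigma=\pm1$, let $x_0$ lie in a small neighbourhood of $I$, and let $|\varepsilon|$ be small. The solution of (3) equal to $x_0$ at $z=-\sigma\infty$ exists for all $z$ and stays in a fixed compact subset of $J$. Its value at $z=\sigma\infty$ is smooth in $(x_0,\varepsilon)$ and has the form*
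$$g_{\sigma,\varepsilon}(x_0)=x_0+\sigma\varepsilon\,U(x_0)+O(\varepsilon^2),$$
*where*
$$\big|\phi'U-c_jA_0e^{\lambda_j\tau}\big|<\alpha\quad\text{on } I_j. \tag{5}$$

*Proof.* **Step 1: an attracting point beside each $I_j$.** The function $v_0$ has constant nonzero sign on $J_j$. Choose $a_j\in J_j\setminus I_j$ to the right of $I_j$ if $v_0>0$ there, and to the left otherwise. Let $S_j\subset J_j$ be the smallest interval containing $I_j$ and $a_j$. For small $\nu>0$, put
$$\chi(x)=\prod_{j=1}^{4N}\frac{(x-a_j)\big(x-a_j-\nu\lambda_j/v_0(a_j)\big)}{(x-a_j)^2+\nu},\qquad v=v_0\chi .$$

The $j$-th factor is positive on $S_j\setminus\{a_j\}$. It vanishes at $a_j$ with derivative $-\lambda_j/v_0(a_j)$. As $\nu\to0$, it tends to $1$ locally uniformly away from $a_j$. Hence, for small $\nu$, the field $v$ points toward $a_j$ throughout $S_j\setminus\{a_j\}$. Moreover, as $\nu\to0$,
$$\mu_j:=-v'(a_j)\to\lambda_j,\qquad v\to v_0\ \text{ uniformly on } I .$$

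Fix $x_j\in I_j$ and define on $S_j\setminus\{a_j\}$
$$\psi_j(x)=v(x)\exp\Big(\lambda_j\tau(x_j)+\mu_j\int_{x_j}^x\frac{dw}{v(w)}\Big).$$
Then $\psi_j\to v_0e^{\lambda_j\tau}$ uniformly on $I_j$. Fix $\nu$ so small that all $\mu_j>0$ and
$$|c_j|\,\big|\phi'\psi_j-A_0e^{\lambda_j\tau}\big|<\alpha/2\quad\text{on }I_j. \tag{6}$$

The function $\mu_j/v(x)+1/(x-a_j)$ is analytic at $a_j$. So $\psi_j$ extends to a smooth nowhere vanishing function on $S_j$.

The flow $\Phi^t$ of $v$ maps $S_j$ into itself for $t\ge0$. For $x\in S_j\setminus\{a_j\}$,
$$\partial_x\Phi^t(x)=\frac{v(\Phi^t x)}{v(x)}=e^{-\mu_jt}\,\frac{\psi_j(\Phi^tx)}{\psi_j(x)}. \tag{7}$$
Integrating from $a_j$ gives
$$|\Phi^t(x)-a_j|\le Ce^{-\mu_jt}\qquad(x\in S_j,\ t\ge0). \tag{8}$$

**Step 2: the first variation.** For $\varepsilon=0$ and $x_0\in I_j$, the solution of (4) is $\Phi^{\Theta(\vartheta)}(x_0)$. It stays in $S_j$ and returns to $x_0$, so contraction and expansion cancel exactly. For any fixed $B$ and $L$, the existence and smoothness assertions now follow from smooth dependence in (4).

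By variation of constants and (7), the coefficient of $\varepsilon$ in $g_{1,\varepsilon}$ is
$$U(x_0)=\int_{-\pi/2}^{\pi/2}\frac{b(\Phi^{\Theta}x_0)}{\partial_x\Phi^{\Theta}(x_0)}\,d\vartheta=\psi_j(x_0)\int_{-\pi/2}^{\pi/2}e^{\mu_j\Theta}\,\frac{b}{\psi_j}(\Phi^\Theta x_0)\,d\vartheta .$$
The map $g_{-1,\varepsilon}$ is the inverse of $g_{1,\varepsilon}$, so its coefficient is $-U$.

Let $\|B\|$ be the largest absolute value of a coefficient of $B$. On $S_j$, the function $b/\psi_j$ has Lipschitz constant $O(\|B\|)$. By (8),
$$U(x_0)=\psi_j(x_0)\,M_j(L)\,\frac{b(a_j)}{\psi_j(a_j)}+O(\|B\|),\qquad M_j(L)=\int_{-\pi/2}^{\pi/2}e^{\mu_jL\cos^2\vartheta}\,d\vartheta .$$
The implied constant is independent of $L$ and of $x_0\in I_j$.

Let $B$ be the polynomial of degree less than $4N$ with
$$B(a_j)=\frac{c_j\,\phi'(a_j)\,\psi_j(a_j)}{M_j(L)}\qquad(1\le j\le4N).$$
As $L\to\infty$, every $M_j(L)$ tends to infinity. Hence $\|B\|\to0$ and $U\to c_j\psi_j$ uniformly on $I_j$. Together with (6), this gives (5) for large $L$. ∎

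## 4. Proof of Theorem 2

### 4.1. The unperturbed ovals

Choose $y_0>1$ such that $y_0^2$ exceeds the value of $\phi$ at every real critical point. Put
$$H(x,y)=y^2-y_0^2+\phi(x),\qquad X_0=\big(2y,\,-\phi'(x)\big).$$
Between its smallest and largest real critical points, $\phi$ is less than $y_0^2$. On each of the two remaining half-lines it is strictly monotone and tends to $+\infty$. Therefore, for $h>0$, the level set $\Gamma_h=\{H=h\}$ is a single periodic orbit of $X_0$.

Let $x_*$ be the largest root of $\phi=y_0^2$. The ray $\Sigma=\{(x,0):x\ge x_*\}$ meets each $\Gamma_h$ once, transversally. We use $h$ as the coordinate on $\Sigma$.

The oval $\Gamma_h$ meets the lines $y=\pm y_0$ exactly at the points $(x,\pm y_0)$ with $\phi(x)=h$. For $h\in K$ these crossings are transversal. Let $\sigma_j$ be the sign of $-\phi'$ on $J_j$. A crossing with $x\in J_j$ is upward if $\sigma_j=1$ and downward if $\sigma_j=-1$.

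### 4.2. Choice of two layers

Choose $\alpha>0$ with
$$(8N+1)\alpha<\min_{l,s}|E(h_{l,s})|.$$
Since $\deg p\le d-1$, for each $\lambda>0$ there are real numbers $p_j$ with
$$e^{\lambda h}\,p\Big(\frac{e^{\lambda h}-1}{\lambda}\Big)=\sum_{j=1}^d p_je^{j\lambda h}.$$
Fix $\lambda$ so small that this function differs from $p$ by less than $\alpha$ on $K$. Put $p_j=0$ for $j>d$.

Apply Lemma 4 twice, with the following data.

| Layer | $A_0$ | $\tau$ | $\lambda_j$ | $c_j$ |
|---|---|---|---|---|
| $+$ | $x\phi'(x)$ | $\log\lvert x\rvert$ | $m$ | $-\sigma_j$ |
| $-$ | $1$ | $\phi(x)$ | $j\lambda$ | $\sigma_jp_j$ |

Denote the resulting objects by $G^\pm_\varepsilon$, $\chi^\pm$, $g^\pm_{\sigma,\varepsilon}$ and $U^\pm$. Since $m$ is even, on $I_j$ we have
$$\big|\sigma_j\phi'U^++x^{m+1}\phi'\big|<\alpha,\qquad \big|\sigma_j\phi'U^--p_je^{j\lambda\phi}\big|<\alpha .$$

For $h\in K$, put
$$\mathcal M(h)=\sum_{j=1}^{4N}\ \sum_{x\in I_j:\ \phi(x)=h}\sigma_j\,\phi'(x)\big(U^+(x)+U^-(x)\big).$$
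Each inner sum has at most one term, and exactly one when $j\le d$. Comparing with (1) gives $|\mathcal M-E|<(8N+1)\alpha$ on $K$. Hence
$$(-1)^s\mathcal M(h_{l,s})>0\quad\text{for all } l,s. \tag{9}$$

### 4.3. The singular return map

A *broken orbit* follows $X_0$, with the following change. On reaching $(x,\pm y_0)$ with $x\in J_j$, it jumps along that line to $(g^\pm_{\sigma_j,\varepsilon}(x),\pm y_0)$ and then continues across the line.

Fix $l$. By transversality, the crossing points of $\Gamma_h$ are analytic in $h$ on a neighbourhood of $K_l$, and their order along $\Gamma_h$ does not depend on $h$. A jump moves a crossing point to the corresponding crossing point of the oval at level
$$\phi\big(g^\pm_{\sigma_j,\varepsilon}(x)\big)=\phi(x)+\varepsilon\sigma_j\phi'(x)U^\pm(x)+O(\varepsilon^2).$$
So, for small $\varepsilon$, the broken orbit starting on $\Sigma$ at $h\in K_l$ makes the same sequence of crossings as $\Gamma_h$. It returns to $\Sigma$ at
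$$\Pi_\varepsilon(h)=h+\varepsilon\mathcal M(h)+O(\varepsilon^2).$$
By (9), we can fix a small $\varepsilon>0$ such that
$$(-1)^s\big(\Pi_\varepsilon(h_{l,s})-h_{l,s}\big)>0\quad\text{for all } l,s. \tag{10}$$

### 4.4. Regularization

For $\delta>0$, define the rational vector field $X_\delta$ by
$$\dot x=2y-\frac1\delta G^+_\varepsilon\Big(x,\frac{y-y_0}{\delta}\Big)-\frac1\delta G^-_\varepsilon\Big(x,\frac{y+y_0}{\delta}\Big),\qquad \dot y=-\phi'(x). \tag{11}$$
It is analytic on all of $\mathbb R^2$.

**Lemma 5.** *For small $\delta$, the first return map $\Pi_{\varepsilon,\delta}$ of $X_\delta$ to $\Sigma$ is defined and analytic near $K$, and $\Pi_{\varepsilon,\delta}=\Pi_\varepsilon+O(\delta^{1/3})$ uniformly on $K$.*

*Proof.* Put $\kappa=\delta^{1/3}$ and consider the two strips $|y\mp y_0|\le\kappa$. Work in a fixed compact rectangle whose interior contains all broken orbits starting in $K$, up to their first return, together with their layer solutions. All constants below are independent of $\delta$ and, by compactness, of the initial point $h\in K$. For bounded $x$,
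$$|G^\pm_\varepsilon|+|\partial_xG^\pm_\varepsilon|\le \frac{C}{1+z^2}. \tag{12}$$

*Crossing a strip.* Consider the upper strip; the lower one is treated identically. While $x$ stays in a compact subset of $J$, the velocity $\dot y$ is bounded away from zero. So we may use $z=(y-y_0)/\delta$ as the independent variable, and (11) becomes
$$\frac{dx}{dz}=\frac{G^+_\varepsilon(x,z)}{\phi'(x)}+O(\delta),\qquad |z|\le\kappa/\delta .$$
The error term has integral $O(\kappa)$. By (12), the main term has a Lipschitz constant in $x$ that is integrable over $z\in\mathbb R$. Also by (12), a solution of (3) varies by only $O(\delta/\kappa)=O(\kappa^2)$ on each tail $|z|\ge\kappa/\delta$.

Suppose an orbit enters the strip within $O(\kappa)$ of the initial point of a jump. By Gronwall's inequality, it stays within $O(\kappa)$ of the corresponding layer solution. In particular it stays over a compact subset of $J$. It therefore leaves through the opposite side, within $O(\kappa)$ of the final point of the jump.

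*Between strips.* Outside the strips, (12) gives
$$|X_\delta-X_0|\le C\delta/\kappa^2=C\kappa .$$
Each smooth arc of a broken orbit meets the two lines and $\Sigma$ only at its endpoints, and does so transversally. Near these endpoints, $\dot y=-\phi'(x)$ is bounded away from zero for both fields.

Suppose an orbit of $X_\delta$ leaves a strip, or $\Sigma$, within $O(\kappa)$ of the start of such an arc. It cannot turn back near that starting point, because $y$ is monotone there. By Gronwall's inequality it follows the arc within $O(\kappa)$. By transversality it reaches the next strip, or $\Sigma$, within $O(\kappa)$ of the end of the arc.

A broken orbit has at most $8N$ jumps before it returns. Applying the two estimates alternately proves that the return map exists and satisfies the stated estimate. It is analytic because $X_\delta$ is analytic and transverse to $\Sigma$. ∎

Fix $\delta$ so small that (10) also holds for $\Pi_{\varepsilon,\delta}$.

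### 4.5. Clearing denominators

Let $D_\pm$ be the positive denominators of $\chi^\pm$, each of degree $8N$. Put
$$W=D(x)^2D_+(x)D_-(x)\big(\delta^2+(y-y_0)^2\big)^2\big(\delta^2+(y+y_0)^2\big)^2 .$$
This polynomial is positive. It has degree $20N$ in $x$ and degree $8$ in $y$, and it clears all denominators in (11).

The components of $X_\delta$ are $O(|x|^{4N})$ for fixed $y$, because $d\le4N$ and $\deg B<4N$ in each layer. They are $O(|y|)$ for fixed $x$. Hence
$$Y=(P,Q):=WX_\delta$$
is a polynomial field of degree at most $24N$ in $x$ and at most $9$ in $y$. It has the same oriented orbits as $X_\delta$.

### 4.6. Hyperbolicity and counting

Put $Y_\omega=Y+\omega(-Q,P)$. This field obeys the same degree bounds. For small $|\omega|$, its return map $\Pi(h,\omega)$ is defined and analytic near $K$, and still satisfies the strict inequalities (10).

By the variational equation, $\partial_\omega\Pi$ is a nonzero multiple of
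$$\int_0^{t_1}\exp\Big(-\int_0^t\operatorname{div}Y_\omega\Big)\,(P^2+Q^2)\,dt>0,$$
where the integrals are taken along the orbit and $t_1$ is its return time. So $\{\Pi(h,\omega)=h\}$ is a smooth curve. By Sard's theorem, we may fix a small $\omega$ that is a regular value of the projection of this curve to the $\omega$-axis. Then $\partial_h\Pi\ne1$ at every fixed point in $K$.

By (10) and the intermediate value theorem, there is a fixed point in each interval $(h_{l,s},h_{l,s+1})$, for $1\le l\le N$ and $0\le s<r$. This gives at least
$$Nr\ge2N^3$$
hyperbolic fixed points. Each corresponding periodic orbit meets the unbounded ray $\Sigma$ exactly once, transversally, and so encloses the part of $\Sigma$ to the left of that crossing. These limit cycles are therefore distinct and nested. Theorem 2 is proved. ∎

## 5. Proof of Theorem 1

Apply Theorem 2 with $N=k^2$, and call the resulting field $(P,Q)$. Every monomial of $P$ or $Q$ can be written as
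$$x^{a+kb}y^c,\qquad 0\le a<k,\quad 0\le b\le24k,\quad 0\le c\le9 .$$
Replace it by $x^a(x^k+\eta y)^by^c$, and call the new field $(P_\eta,Q_\eta)$. As $\eta\to0$, this field converges to $(P,Q)$ in $C^1$ on compact sets. Finitely many nested hyperbolic limit cycles persist under such perturbations. So we can fix $\eta>0$ for which $(P_\eta,Q_\eta)$ has at least $2k^6$ of them.

The map
$$(x,y)\mapsto(\xi,\zeta)=(x,\ x^k+\eta y)$$
is a polynomial automorphism of $\mathbb R^2$. In the new coordinates the system is
$$\dot\xi=P_\eta,\qquad \dot\zeta=k\xi^{k-1}P_\eta+\eta Q_\eta .$$
Here $P_\eta$ and $Q_\eta$ are linear combinations of the polynomials
$$\xi^a\zeta^b(\zeta-\xi^k)^c,$$
each of total degree at most $(k-1)+24k+9k$. The system therefore has total degree at most $2(k-1)+33k<35k$, and it has at least $2k^6$ nested hyperbolic limit cycles. Taking $k=\lfloor n/35\rfloor$ gives the asymptotic bound. ∎
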